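\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cost{\mathfrak c}
\def\yy{\langle y\rangle}

\begin{document}
\title[Non-uniqueness for semilinear wave equations]{Non-uniqueness of finite energy solutions for defocusing semilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the real scalar equation $\square u+|u|^{p-1}u=0$ on $\R^{1+d}$. For every $d\geq4$ and all sufficiently large $p$, we construct non-zero weak solutions which are continuous in time with values in the energy space and have compact support in space-time. Hence the weak solutions of Segal, Lions and Strauss are not unique and need not conserve energy. For a dense set of initial data, uniqueness fails even among solutions satisfying the energy inequality. The proof removes an external source, in infinitely many steps, by means of the artificial sources which are created in the nonlinear interaction of high frequency waves.
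\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{The uniqueness problem}
We study real valued solutions of the defocusing wave equation
\begin{equation}\label{nlw}
\square u+|u|^{p-1}u=0,\qquad \square=\partial_t^2-\Delta,\quad (t,x)\in\R\times\R^d .
\end{equation}
The energy space is $\mathcal E=(H^1\cap L^{p+1})(\R^d)\times L^2(\R^d)$, and the energy is
\[
\mathrm E(u;t)=\int_{\R^d}\Big(\frac12|\partial_tu|^2+\frac12|\nabla_xu|^2+\frac{|u|^{p+1}}{p+1}\Big)dx .
\]
A \emph{weak solution} on a time interval $I$ is a solution of \eqref{nlw} in the sense of distributions with $(u,\partial_tu)\in L^\infty_{\rm loc}(I;\mathcal E)$. The pair $(u,\partial_t u)$ is then weakly continuous in $t$, so its initial value is defined.

By the work of Segal \cite{Se}, Lions \cite[Chapter 1]{Li} and Strauss \cite{St}, for every $p>1$ and all data in $\mathcal E$ there is a weak solution on $[0,\infty)$ such that
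\begin{equation}\label{ei}
\mathrm E(u;t)\leq \mathrm E(u;0),\qquad t\geq0 .
\end{equation}
These solutions are obtained by compactness. The problem, which goes back to these works, is whether weak solutions are unique, and whether they conserve energy, for every $p$.

For $d\geq 3$, uniqueness was proved for $p\leq\frac d{d-2}$ in \cite{Li} and for $p<\frac{d+2}{d-2}$ by Ginibre and Velo \cite{GV}. For the critical exponent $p=\frac{d+2}{d-2}$ with $d\geq4$, see Masmoudi and Planchon \cite{MP}. In the supercritical range, Struwe \cite{Str} showed that a smooth solution is unique among the weak solutions which satisfy \eqref{ei}.

The negative results in the supercritical range concern loss of regularity and instability \cite{Le,IMM}, and blow-up of smooth vector valued or complex valued solutions \cite{Tao,SWZ}. Non-uniqueness of finite energy solutions is known for wave maps \cite{ST,Wi}. As far as we know, no example of non-uniqueness or of non-conservation of energy was known for \eqref{nlw}, for any $d$ and $p$.

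\subsection{Non-uniqueness and removal of sources}
We answer both questions in the negative. Let $\mathcal X$ be the space of functions $u$ with $(u,\partial_tu)\in C(\R;\mathcal E)$. For each $d\geq4$ there is a number $p_0(d)$ for which the three theorems below hold. The exponent $p$ need not be an integer.

\begin{theorem}\label{main1}
Let $d\geq4$, $p\geq p_0(d)$, and let $\Omega\subset\R^{1+d}$ be open and non-empty. Then \eqref{nlw} has a non-zero weak solution $u\in\mathcal X$ whose support is a compact subset of $\Omega$.
\end{theorem}

Since the support is as small as we like, uniqueness also fails for the Dirichlet problem in any domain of $\R^d$, which is the setting of \cite{Li}. The theorem follows from a stronger statement: any compactly supported $C^1$ source can be removed by a perturbation of finite energy.

\begin{theorem}\label{main2}
Let $d\geq4$, $p\geq p_0(d)$, and let $\Omega\subset\R^{1+d}$ be open. Assume that $v\in C^3(\Omega)$ and that $\square v+|v|^{p-1}v$ has compact support in $\Omega$. Then for every $\epsilon>0$ there is $W\in\mathcal X$, with compact support in $\Omega$ and $\sup_t\|W(t)\|_{L^2}<\epsilon$, such that $v+W$ solves \eqref{nlw} in $\mathcal D'(\Omega)$.
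\end{theorem}

In particular, every function in $C_0^\infty(\R^{1+d})$ is a limit in $C(\R;L^2)$ of weak solutions.

\subsection{Solutions satisfying the energy inequality}
Theorem \ref{main1} shows that \eqref{ei} cannot be dropped from Struwe's theorem. The next result shows that \eqref{ei} does not restore uniqueness for general data.

\begin{theorem}\label{main3}
Let $d\geq4$ and $p\geq p_0(d)$.
\begin{enumerate}
\item For all data in $C_0^\infty(\R^d)\times C_0^\infty(\R^d)$ there are uncountably many weak solutions on $[0,\infty)$.
\item For all data in a dense subset of $\mathcal E$ there are uncountably many weak solutions on $[0,\infty)$ which satisfy \eqref{ei}.
\end{enumerate}
\end{theorem}

\subsection{Cases which are not covered}
The number $p_0(d)$ given by the proof is very large, and we do not compute it. We prove nothing for $\frac{d+2}{d-2}<p<p_0(d)$, nor for $d\leq3$. The restriction on the dimension is essential for the method, as explained after the proof of Proposition \ref{model}. We also make no claim about uniqueness among solutions whose energy is non-increasing.

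\subsection{Outline of the paper}
Our starting point comes from inverse problems. Kurylev, Lassas and Uhlmann \cite{KLU} and Lassas, Uhlmann and Wang \cite{LUW} let linear waves meet at a point, where the nonlinear term acts as an artificial point source. They use such sources to probe a space-time. We use them to cancel a real source.

The waves needed for this must themselves be generated by a source, so the procedure has to be repeated at smaller and smaller scales. Repeatedly replacing a force by one of higher frequency is the scheme used by Shnirelman \cite{Sh} for the Euler equations, see also \cite{Sc,DS}. Concentrated building blocks play a similar role in the work of Buckmaster and Vicol \cite{BV}.

The difficulty is to keep the energy finite. At length scale $w$ the nonlinearity is felt only when $|u|$ is close to a level $A\approx w^{-2/(p-1)}$. The energy spent in one step is bounded by $A$ times the $L^1$ norm of the source. So this norm has to decrease faster than $A$ grows. We use linear waves which redistribute the source \emph{without changing its sign}, so that its $L^1$ norm does not grow, and which on average move it to places where $u$ is closer to the level. Such waves exist for $d\geq4$ for an arithmetic reason. Once the source sits near the level, the nonlinear interaction cancels a fraction $(\log p)^{-C}$ of it in each step, whereas $A$ grows only by a fraction $O(p^{-1}\log p)$.

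In Section \ref{prel} we define a cost which keeps track of these effects. The linear waves are constructed in Section \ref{linear}. In Section \ref{inter} we analyze their nonlinear interaction and show that one step lowers the cost. The theorems are proved in Section \ref{proofs}.

\section{Wave equations with sources on small cells}\label{prel}
\subsection{Notations}
We write $z=(t,x)$ and denote by $\nabla$ the gradient in $z$. Let
\[
f(u)=|u|^{p-1}u,\qquad R(u)=-\square u-f(u).
\]
We call $R(u)$ the \emph{source} of $u$. The letters $c,C$ denote positive constants which depend only on $d$. In particular, they do not depend on $p$. Throughout, $p$ is assumed to be sufficiently large depending on $d$. We put
\[
\alpha=\frac2{p-1},\qquad s=12\alpha,\qquad M=\sqrt p,\qquad L=\frac{\log p}p .
\]

\subsection{Cells}
We need estimates on every time slice, so we use cells without horizontal faces. Let
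\[
P=\{(t,x):x\in[0,1]^d,\ 0\leq t-x_1\leq1\}.
\]
A \emph{cell} of size $\ell\in(0,1]$ is a set $Q=z_Q+\ell P$, where $z_Q=(t_Q,x_Q)$. Cells of a given size tile $\R^{1+d}$, and for each integer $K\geq1$ a cell of size $\ell$ is divided into $K^{d+1}$ cells of size $\ell/K$.

The slice of $Q$ at time $t$ is denoted by $Q_t$. We have $|P_t|=(1-|t-1|)_+$. Define
\begin{equation}\label{phi}
\varphi_Q(t)=|Q_t|+p^{-2}\ell^d\,1_{[t_Q,t_Q+2\ell]}(t).
\end{equation}
Since $1_{[0,2]}(t)\leq|P_{t-1}|+|P_t|+|P_{t+1}|$, we have
\begin{equation}\label{phi2}
\varphi_Q(t)\leq|Q_t|+p^{-2}\big(|Q_{t-\ell}|+|Q_t|+|Q_{t+\ell}|\big).
\end{equation}

For $u\in C^3(Q)$ let $u_Q(z)=\ell^\alpha u(z_Q+\ell z)$, $z\in P$. As $\alpha p=\alpha+2$, we have $R(u_Q)(z)=\ell^{\alpha+2}R(u)(z_Q+\ell z)$.

\subsection{The cost of a source}
For $A>0$ and $|v|\leq A$ let
\[
\psi(A,v)=A\big(1+M(e^{-2v/A}-e^{-2})\big).
\]
This is the price of a unit of positive source at a point where the wave has the value $v$. It is lowest when $v=A$.

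\begin{definition}\label{defcost}
A function $u\in C^3(P)$ with source $R=R(u)$ is \textbf{admissible} on $P$ if
\[
\sup_P|u|\leq1,\qquad\sup_P|\nabla u|\leq1,\qquad b:=\sup_P|R|+\sup_P|\nabla R|\leq1 .
\]
If $b=0$ its \textbf{cost} is $\cost(u,P)=0$. If $b>0$ we put
\begin{equation}\label{level}
N=\lceil p^4/b\rceil,\qquad w=N^{-12},\qquad A=(pw^2)^{-1/(p-1)},
\end{equation}
\[
\cost(u,P)=\sup_P\Big(|R|\,\psi\big(A,\operatorname{sgn}(R)u\big)\Big)+A\sup_P|\nabla R| .
\]
A function $u$ is admissible on a cell $Q$ of size $\ell$ if $u_Q$ is admissible on $P$. In this case $\cost(u,Q)=\ell^{-2\alpha-2}\cost(u_Q,P)$.
\end{definition}

Since $A^{p-1}=N^{24}/p\geq p^{95}$, we have
\begin{equation}\label{Abound}
1\leq(1-90L)A,\qquad A\leq N^s\leq N .
\end{equation}

\begin{lemma}\label{weight}
Let $|v|\leq A$ and $a\geq0$.
\begin{enumerate}
\item $A\leq\psi\leq9MA$, \ $-15M\leq\partial_v\psi\leq-M/4$ \ and \ $|\partial_v^2\psi|\leq30M/A$.
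\item $\psi((1+a)A,v)\leq\psi(A,v)+2MAa$.
\item If $v\leq-0.49A$, then $\psi((1+a)A,v)\leq\psi(A,v)+A(a+100Ma^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is a direct computation. We have $\partial_A\psi=1+Mk(v/A)$ with $k(y)=(1+2y)e^{-2y}-e^{-2}\leq1$, which gives (2). Also $k(y)\leq0$ for $y\leq-0.48$. This gives (3) for $a\leq0.02$, and for $a\geq0.02$ it follows from (2).
\end{proof}

By part (1),
\begin{equation}\label{costb}
Ab\leq\cost(u,P)\leq9MAb .
\end{equation}
As $A\geq1$ and $\ell\leq1$, it follows that on any cell on which $u$ is admissible
\begin{equation}\label{costR}
\sup_Q|R(u)|\leq\cost(u,Q).
\end{equation}

\section{Linear waves produced by positive sources}\label{linear}
Nothing in this section depends on $p$. We look for a positive time-periodic source which does not radiate. As in \cite{DW}, this is achieved when its Fourier transform vanishes on a sphere. We place the sphere just outside a sphere which carries unusually many lattice points. The effect of such clusters of eigenvalues on the size of resolvents is studied in \cite{BSSY}.

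\subsection{Sums of four squares}
For an integer $J\geq1$ let
\[
\Phi_J(y)=1+\prod_{i=1}^4\ \sum_{|m|<J}\Big(1-\frac{|m|}J\Big)e^{\mathrm i my_i}=\sum_{k\in\Z^4}a_ke^{\mathrm i k\cdot y}.
\]
The Fej\'er kernel is non-negative, so $\Phi_J\geq1$. Also $0\leq a_k\leq2$, and $a_k=0$ for $|k|\geq2J$. For $m,n\in\Z$ put
\[
\kappa(m)=\frac1{m+\frac12}-\frac1{(2m+1)^2},\qquad G_J(n)=\sum_ka_k^2\,\kappa(n-|k|^2).
\]

\begin{lemma}\label{arith}
We have $\sup\{J^{-2}G_J(n):J\geq1,\ n\geq0\}=\infty$.
\end{lemma}
\begin{proof}
Let $q$ be a product of distinct odd primes, and let $q^3\nu(m)$ be the number of $k\in(\Z/q\Z)^4$ with $|k|^2\equiv m$. Modulo an odd prime $l$, the number of solutions is $l^3-l$ if $l\nmid m$ and $l^3+l^2-l$ if $l\mid m$, see \cite[Theorem 6.26]{LN}. Therefore
\[
\nu(m)=\prod_{l\mid q}\big(1-l^{-2}+l^{-1}1_{l\mid m}\big).
\]
Thus $\nu$ is even, and $\nu(m)\leq\sum_{e\mid m}e^{-1}\leq1+\log m$ for $m\geq1$. Since the sum of the reciprocals of the primes diverges, $\nu(0)$ can be made arbitrarily large by the choice of $q$.

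Let $J^2\geq q$ and $T_J=\sum a_k^2\geq cJ^4$. We sum $G_J(n)$ over the multiples $n$ of $q$ with $|n|\leq8J^2$. For fixed $k$, the number $m=n-|k|^2$ then runs over all $m\equiv-|k|^2 \pmod q$ with $|m|\leq4J^2$, and over at most $CJ^2/q$ further values, for which $|\kappa(m)|\leq CJ^{-2}$. Hence
\[
\frac1{T_J}\sum_nG_J(n)\geq\sum_{|m|\leq4J^2}\kappa(m)\,\frac1{T_J}\sum_{|k|^2\equiv-m}a_k^2-\frac Cq .
\]
Let $J\to\infty$ with $q$ fixed. By comparison with Riemann sums, the factor multiplying $\kappa(m)$ tends to $\nu(m)/q$. It depends only on $m$ modulo $q$, and the symmetric sums of $\kappa$ over each residue class converge. So the first term on the right tends to
\[
\frac1q\Big(\nu(0)\kappa(0)+\sum_{m\geq1}\nu(m)\big(\kappa(m)+\kappa(-m)\big)\Big)\geq\frac{\nu(0)-C}q ,
\]
because $\kappa(0)=1$ and $\kappa(m)+\kappa(-m)=O(m^{-2})$.

There are at most $17J^2/q$ values of $n$. If $\nu(0)$ is large and then $J$ is large, one of them satisfies $G_J(n)\geq c\nu(0)J^2$. Finally $n\geq0$, since $\kappa(m)<0$ for $m<0$.
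\end{proof}

\subsection{The model wave}
Let $\Gamma_0$ be the Newtonian kernel on $\R^d$, so that $-\Delta\Gamma_0=\delta$.

\begin{prop}\label{model}
Let $d\geq4$. There are $\omega>0$ and real Schwartz functions $\rho,\zeta$ on $\R^d$ with $\rho>0$, $\int\rho=1$ and $(\Delta+\omega^2)\zeta=\rho$, such that the functions
\[
S(\theta,y)=\big(1+\tfrac12\cos\theta\big)\rho(y),\qquad Z(\theta,y)=-\Gamma_0*\rho(y)+\tfrac12\zeta(y)\cos\theta
\]
satisfy $\max Z=1$ and
\begin{equation}\label{lift}
\gamma:=\frac1{2\pi}\int_0^{2\pi}\!\!\int_{\R^d}SZ\,dy\,d\theta>0 .
\end{equation}
\end{prop}

Note that $-\square\,[Z(\omega t,x)]=S(\omega t,x)$.

\begin{proof}
Choose a Schwartz function $\chi>0$ with $\hat\chi$ supported in the unit ball. For example, convolve a Gaussian with the square of a suitable real band-limited function. Put $\delta=1/40$, regard $\Z^4$ as a subset of $\R^d$, and let
\[
\rho(y)=\chi(\delta y/J)\,\Phi_J(y_1,\dots,y_4),\qquad\omega^2=n+\tfrac12,\quad n\geq 0 .
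\]
Then $\hat\rho$ is supported in the disjoint balls consisting of the points $\xi=k+\delta\eta/J$, where $|\eta|\leq1$ and $a_k\neq0$. On such a ball $\big||\xi|^2-|k|^2\big|\leq5\delta=1/8$. So $\hat\zeta=\hat\rho/(\omega^2-|\xi|^2)$ defines a real Schwartz function. With $D=n+\frac12-|k|^2$ we have on the same ball
\[
\frac1{\omega^2-|\xi|^2}\geq\frac1D-\frac1{4D^2}=\kappa(n-|k|^2).
\]
Let $\sigma$ be the probability measure proportional to $|\hat\chi(\eta)|^2d\eta$. By Plancherel's theorem, with the same factor $\beta>0$ in both lines,
\begin{align*}
\beta\int\rho\,\zeta&=\sum_ka_k^2\int\frac{d\sigma(\eta)}{\omega^2-|k+\delta\eta/J|^2}\geq G_J(n),\\
\beta\int\rho\,(\Gamma_0*\rho)&=\sum_ka_k^2\int\frac{d\sigma(\eta)}{|k+\delta\eta/J|^2}\leq CJ^2+C\sum_{k\in\Z^4,\ 0<|k|<2J}|k|^{-2}\leq CJ^2 .
\end{align*}
Now $\gamma=\frac18\int\rho\zeta-\int\rho(\Gamma_0*\rho)$, and Lemma \ref{arith} gives $J$ and $n$ for which $\gamma>0$.

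It follows that $Z$ is positive somewhere. As $Z\to0$ for $|y|\to\infty$, it has a positive maximum. We multiply $\rho$ and $\zeta$ by a constant to make this maximum $1$. Finally, replacing $(\rho,\zeta,\omega)$ by $(\tau^2\rho(\tau\,\cdot),\zeta(\tau\,\cdot),\tau\omega)$ for a suitable $\tau>0$ gives $\int\rho=1$ and preserves the other properties.
\end{proof}

We remark that the proposition is false for $d=3$. There $\zeta=-(4\pi|y|)^{-1}e^{\mathrm i\omega|y|}*\rho$, so $|\zeta|\leq\Gamma_0*\rho$ and $Z<0$.

From now on $S$, $Z$ and $\omega$ are fixed. They depend only on $d$.

\subsection{Arrays of model waves}\label{arrays}
Let $h>0$, $0<w\leq r$, and let $N\geq3$ be an integer. Put
\begin{equation}\label{mu}
\mu=hw^{d-2}r^{-d}.
\end{equation}
We divide $\R^d$ into the \emph{boxes} $rj+[-r/2,r/2)^d$, $j\in\Z^d$. For $x$ in the $j$-th box we write
\begin{equation}\label{local}
y=\frac{x-rj}w,\qquad\theta_j=\frac{\omega t}w+\frac{2\pi j_1}N,\qquad S=S(\theta_j,y),\qquad Z=Z(\theta_j,y).
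\end{equation}
The function $\yy=(1+|y|^2)^{1/2}$ changes by at most a bounded factor when $x$ moves by a distance $w$, also across the faces of the boxes.

A \emph{block} is the union of $N$ boxes for which $j_2,\dots,j_d$ and $\lfloor j_1/N\rfloor$ are the same. At any time, the phases $\theta_j$ in a block are equally spaced on the circle.

\begin{lemma}\label{array}
There is $U\in C^\infty(\R^{1+d})$ such that, with $\Sigma=\mu-\square U$,
\begin{gather*}
|U-hZ|\leq C\mu r^2,\qquad|\nabla^iU|\leq Chw^{-i}\yy^{2-d-i}\quad(i=0,1,2),\\
|\Sigma-hw^{-2}S|\leq C\mu(w/r)^d,\qquad|\Sigma|+w|\nabla\Sigma|\leq Chw^{-2}\yy^{-d-2}.
\end{gather*}
\end{lemma}
\begin{proof}
Let $\Gamma$ be a $\Z^d$-periodic solution of $-\Delta\Gamma=\sum_j\delta_j-1$. Define
\[
U=-\mu r^2\int\Gamma\Big(\frac{x-wy'}r\Big)\rho(y')\,dy'+\frac h2\sum_j\zeta\Big(\frac{x-rj}w\Big)\cos\theta_j .
\]
Then $\Sigma=hw^{-2}\sum_jS(\theta_j,(x-rj)/w)$. The last two estimates follow from the rapid decay of $\rho$ and the identity $hw^{-2}(w/r)^d=\mu$.

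For the first two we may assume that $x$ is in the box $j=0$. If we replace $\Gamma$ by $\Gamma_0$ and keep only the term $j=0$ of the sum, we obtain exactly $hZ$. We claim that
\begin{equation}\label{UZ}
|\nabla^i(U-hZ)|\leq C\mu r^{2-i}=Chw^{-i}(w/r)^{d-2+i},\qquad i=0,1,2 .
\end{equation}
The terms $j\neq0$ of the sum satisfy this bound because $\zeta$ is a Schwartz function. In the integral we split $\rho$, by a smooth cut-off at scale $r/w$, into a part supported in $|y'|\leq r/(4w)$ and a part supported in $|y'|\geq r/(8w)$. For the first part we use that $\Gamma-\Gamma_0$ is smooth on $[-\frac34,\frac34]^d$. For the second part we put the derivatives on $\rho$. Since $\Gamma-\Gamma_0$ is uniformly locally integrable, its contribution is $\mu r^{2-i}O((w/r)^k)$ for every $k$. This proves \eqref{UZ}.

It remains to note that $\yy\leq Cr/w$ and $|\nabla^i(\Gamma_0*\rho)(y)|\leq C\yy^{2-d-i}$.
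\end{proof}

\section{Analysis of the nonlinear interactions}\label{inter}
In this section we prove the following proposition, which is one step of the construction.

\begin{prop}\label{step}
Let $u$ be admissible on a cell $Q$. There are a smooth function $W$, compactly supported in the interior of $Q$, and a division of $Q$ into finitely many cells $Q'$, such that $u+W$ is admissible on each $Q'$ and for all $t\in\R$
\begin{align}
\sum_{Q'}\cost(u+W,Q')\,\varphi_{Q'}(t)&\leq(1-p^{-2})\,\cost(u,Q)\,\varphi_Q(t),\label{gain}\\
\int\big(|\nabla W|^2+|W|^{p+1}\big)(t,x)\,dx&\leq Cp^2\,\cost(u,Q)\,\varphi_Q(t).\label{energy}
\end{align}
\end{prop}

\subsection{Assumptions and notations}\label{setup}
Under rescaling, both sides of both inequalities are multiplied by $\ell^{d-2-2\alpha}$. So we assume $Q=P$. If $b=0$ we take $W=0$ and do not divide $P$.

Let $b>0$. We write $R=R(u)$ and $\cost=\cost(u,P)$, take $N,w,A$ from \eqref{level}, and put
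\[
K=\lceil p^5\rceil N^{12},\qquad H=Aw^{-2}=pA^p,\qquad h_0=\frac{A\log^2p}{p}.
\]
The cells $Q'$ are those of the division of $P$ into cells of size $1/K$. We also use the coarser division into cells of size $1/N$, which we call \emph{patches}. Each $Q'$ lies in one patch, and at most $CN^d$ patches meet a given time slice.

We define $W$ on each patch separately. Fix a point $z_0$ in the patch. If $|R(z_0)|<b/N$, the patch is \emph{idle} and we put $W=0$ there. Otherwise it is \emph{active}. The cost is unchanged when $u$ is replaced by $-u$. So when working on an active patch we may assume that
\[
\mu:=R(z_0)\geq b/N .
\]
Let $v_0=u(z_0)$. On the patch we have $|R-\mu|\leq Cb/N$ and $|u-v_0|\leq C/N$. We distinguish three types of active patches, and choose the amplitude $h$ accordingly:
\[
\begin{array}{lll}
\text{type I:}&v_0\geq A-h_0,&h=A-v_0;\\
\text{type II:}&-A/2\leq v_0<A-h_0,\qquad&h=h_0/2;\\
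\text{type III:}\quad&v_0<-A/2,&h=A/p .
\end{array}
\]
By \eqref{Abound}, $h\geq90LA$ for type I. In all cases $A/p\leq h\leq h_0$.

We define $r$ by \eqref{mu}. Since $h\leq N$, $N^{-2}\leq\mu\leq1$ and $d\geq4$, we have $r^d\leq N^3w^{d-2}\leq(Nw^{1/2})^d$ and $(r/w)^d=hw^{-2}/\mu\geq N^{24}/p$. Therefore
\begin{equation}\label{rbound}
r\leq N^{-5},\qquad(w/r)^d\leq N^{-1}.
\end{equation}

Let $\vartheta$ be a smooth function, compactly supported in the interior of the patch, with $0\leq\vartheta\leq1$ and $|\nabla^i\vartheta|\leq CN^{2i}$ for $i\leq3$. We require $\vartheta=1$ at the points of the patch at distance at least $N^{-2}$ from its boundary. With $U$ from Lemma \ref{array}, we put
\[
W=\vartheta U,\qquad u'=u+W,\qquad R'=R(u').
\]
We use the notations \eqref{local}. Since $N^2w\yy\leq CN^2r\leq C$, Lemma \ref{array} gives
\begin{gather}
|W|\leq Ch\yy^{2-d},\qquad|\nabla W|\leq Chw^{-1}\yy^{1-d},\label{Wb}\\
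u'=v_0+\vartheta hZ+O(1/N).\label{uprime}
\end{gather}

Errors will be measured by the functions
\[
Y_1=hw^{-2}\yy^{-d-2},\qquad Y_2=N^2hw^{-1}\yy^{1-d},
\]
which we set equal to zero on idle patches. Each of them changes by at most a bounded factor on a cell $Q'$. By \eqref{mu} and \eqref{rbound}, their mean values over a box satisfy
\begin{equation}\label{means}
\operatorname{mean}(\yy Y_1)\leq C\mu\leq Cb,\qquad\operatorname{mean}(Y_2)\leq CN^2\mu r\leq Cb/N .
\end{equation}

We can already prove \eqref{energy}. By \eqref{Wb}, we have $|W|\leq A\yy^{2-d}$. So $|W|^{p+1}\leq CA^{p-1}h^2\yy^{(p+1)(2-d)}$, where $A^{p-1}\leq w^{-2}$. Hence the integral of $|\nabla W|^2+|W|^{p+1}$ over a box is at most $Ch^2w^{d-2}=Ch\mu r^d\leq CAbr^d$. The boxes meeting a slice of a patch have total volume at most $CN^{-d}$. Thus the left side of \eqref{energy} is at most $CAb\leq C\cost$. It vanishes unless $0\leq t\leq2$, and then $\varphi_P(t)\geq p^{-2}$.

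\subsection{The artificial sources}
The source created by the nonlinearity is
\[
E=f(u+W)-f(u).
\]
We call $z$ an \emph{interaction point} if it lies in a patch of type I and $Z\geq1/3$ at $z$. At such points $|y|\leq C$, and hence $S\geq c$. The next lemma says that $E$ is negligible away from these points, and that at these points it cancels a part of $hw^{-2}S$.

\begin{lemma}\label{artificial}
We have $|u'|\leq A+C/N$ on $P$. Let $z$ be a point of a cell $Q'$ in an active patch.
\begin{enumerate}
\item If $z$ is not an interaction point, then $|E|+w|\nabla E|\leq C(p^{-8}Y_1+Y_2)$ on $Q'$.
\item If $z$ is an interaction point, then $|E|+w|\nabla E|\leq CY_1$ on $Q'$.
\item If $z$ is an interaction point and $\vartheta(z)=1$, then $0\leq E(z)\leq\frac12hw^{-2}S$. If moreover $Z\geq1-(\log p)^{-2}$ at $z$, then $E(z)\geq c(\log p)^{-2}hw^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
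Put $A_-=(1-10L)A$. Then $A_--1\geq80LA$ by \eqref{Abound}, and $pA_-^{p-1}\leq p^{-9}w^{-2}$. We use \eqref{uprime} and $-C\leq Z\leq1$.
\begin{itemize}
\item For type II, $-A/2-Ch_0\leq u'\leq A-h_0/2+C/N$. So $|u'|\leq A_-$.
\item For type III, $|u'|\leq1+CA/p\leq A_-$.
\item For type I, $0\leq u'\leq A+C/N$. If $z$ is not an interaction point, then $U\leq h/2$ on $Q'$, because $U$ changes by at most $Chp^{-5}$ there. Hence $u'\leq A-h/2+C/N\leq A_-$ on $Q'$.
\end{itemize}
On idle patches $|u'|\leq1$. This proves the first assertion.

(1) We have just seen that $|u'|\leq A_-$ on $Q'$. So at each point of $Q'$ both $|u|$ and $|u'|$ are at most
\[
\Xi=1+\tau(A_--1),\qquad\tau=\min\Big(1,\frac{|W|}{A_--1}\Big)\leq C(\log p)\yy^{2-d}.
\]
By convexity $\Xi^{(p-1)/2}\leq1+\tau A_-^{(p-1)/2}$, and therefore
\[
p\,\Xi^{p-1}\leq2p+2\tau^2p^{-9}w^{-2}.
\]
The mean value theorem and $|\nabla u|\leq1$ give
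\[
|E|\leq p\,\Xi^{p-1}|W|,\qquad|\nabla E|\leq p^2\,\Xi^{p-2}|W|+p\,\Xi^{p-1}|\nabla W| .
\]
Since $pw\leq1$, we conclude from \eqref{Wb} that
\[
|E|+w|\nabla E|\leq Cph\yy^{2-d}+Cp^{-8}hw^{-2}\yy^{3(2-d)}.
\]
The first term is at most $CY_2$. The second is at most $Cp^{-8}Y_1$, because $3(d-2)\geq d+2$.

(2) As $N\geq p^4$, we have $p(A+C/N)^{p-1}\leq Cw^{-2}$. Hence $w|\nabla E|\leq Chw^{-2}$ and
\begin{equation}\label{Esup}
|E|\leq CA^p=CH/p\leq C(\log p)^{-1}hw^{-2},
\end{equation}
where we used $h\geq90LA$. Since $|y|\leq C$, this proves (2).

(3) Here $W(z)=hZ+O(r^2)>0$, so $E(z)\geq0$. The upper bound follows from \eqref{Esup} and $S\geq c$. If $Z\geq1-(\log p)^{-2}$, then
\[
u'(z)\geq A-h_0(\log p)^{-2}-C/N\geq A(1-2/p).
\]
Thus $E(z)\geq cA^p-1$. Since $A^p\geq p^{95}$ and $A^p=(\log p)^{-2}h_0w^{-2}$, the lower bound follows.
\end{proof}

\subsection{The new source}
Fix $t\in[0,2]$. A block $B$ of an active patch is \emph{inner} if $\{t\}\times B$ lies in the patch, at distance at least $2N^{-2}$ from its boundary. The other blocks which meet the slice of the patch are \emph{outer}. Blocks have diameter at most $CN^{-4}$, and no face of the patch is horizontal. So the outer blocks of one patch have total volume at most $CN^{-d-1}$.

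Define a function $F$ on $P_t$ as follows. On inner blocks, $F=hw^{-2}S-E$ at interaction points and $F=hw^{-2}S$ at all other points. Elsewhere $F=0$. By Lemma \ref{artificial},
\begin{equation}\label{Fb}
\tfrac12hw^{-2}S\leq F\leq hw^{-2}S\quad\text{on inner blocks.}
\end{equation}

\begin{lemma}\label{newsource}
Let $z=(t,x)\in Q'$. Then
\begin{equation}\label{Xb}
\sup_{Q'}|R'-F(x)|+K^{-1}\sup_{Q'}|\nabla R'|\leq X(x):=Cp^{-5}Y_1+X_0,
\end{equation}
where $X_0=C\big(b/N+Y_2+(b+Y_1)1_{\rm outer}\big)$. Moreover $\int_{P_t}X_0\,dx\leq Cb/N$.
\end{lemma}
\begin{proof}
On an idle patch $R'=R$, and the left side of \eqref{Xb} is at most $Cb/N$. On an active patch
\[
R'=(R-\vartheta\mu)-[\square,\vartheta]U+(\vartheta\Sigma-E).
\]
The cell $Q'$ has diameter at most $C/K\leq Cp^{-5}w$, and $\vartheta=1$ on $Q'$ if $x$ is in an inner block.

The first term is $O(b/N)$ on $Q'$ if $x$ is in an inner block, and $O(b)$ otherwise. Its gradient is $O(N^2b)$, and $N^2b/K\leq b/N$.

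By Lemma \ref{array}, the second term and $w$ times its gradient are $O(Y_2)$.

By Lemmas \ref{array} and \ref{artificial}, the third term and $w$ times its gradient are $O(Y_1+Y_2)$. This suffices on outer blocks. On inner blocks it shows that the third term changes by $O(p^{-5}(Y_1+Y_2))$ on $Q'$. Its value at $z$ differs from $F(x)$ by $O(b/N+p^{-8}Y_1+Y_2)$, by the same lemmas and \eqref{rbound}. This proves \eqref{Xb}.

The bound for $\int X_0$ follows from \eqref{means} and the bound for the volume of the outer blocks.
\end{proof}

We now check that $u'$ is admissible on each $Q'$. Since $K^\alpha=A(pK^2w^2)^{1/(p-1)}$, we have
\[
(1+L)A\leq K^\alpha\leq2A,\qquad p^{10}H\leq K^{\alpha+2}\leq p^{11}H .
\]
Thus $|u'|\leq K^\alpha$ by Lemma \ref{artificial}, and $|\nabla u'|\leq1+Ch/w\leq K^{\alpha+1}$. Put
\[
m=\sup_{Q'}|R'|+K^{-1}\sup_{Q'}|\nabla R'| .
\]
By \eqref{Xb}, used at any time at which $Q'$ has a non-empty slice, $m\leq CH\leq K^{\alpha+2}$. These are the three conditions of Definition \ref{defcost}.

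If $m=0$ the cost of $Q'$ is zero. If $m>0$, the homogeneity of $\psi$ gives
\begin{equation}\label{childcost}
\cost(u',Q')=\sup_{Q'}\Big(|R'|\,\psi\big(A',\operatorname{sgn}(R')u'\big)\Big)+A'K^{-1}\sup_{Q'}|\nabla R'|,
\end{equation}
where $A'=A(Kw)^\alpha\lceil p^4K^{\alpha+2}/m\rceil^s$. In particular,
\begin{equation}\label{Aprime}
A\leq K^\alpha\leq A'\leq A\lambda(m),\qquad\lambda(m):=(p^{16}H/m)^s .
\end{equation}
The function $\lambda$ is decreasing, and $m\lambda(m)$ is increasing and subadditive.

\subsection{Decrease of the cost}
We keep $t$ fixed. On an active patch let
\[
v=v_0+hZ,\qquad a=(p^{18}/S)^s-1\geq0 .
\]
Then $|v|\leq A$, and $v\leq-0.49A$ for type III. Define
\[
\Psi=\psi(A,v)+\begin{cases}2MAa&\text{for types I and II},\\ A(a+100Ma^2)&\text{for type III}.\end{cases}
\]
On idle patches we put $\Psi=0$.

\begin{lemma}\label{pointwise}
If $z=(t,x)\in Q'$, then
\[
\cost(u',Q')\leq F\Psi+CMA\big(p^{-4}F+X\lambda(X)\big),
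\]
where the right side is evaluated at $z$.
\end{lemma}
\begin{proof}
We may assume $m>0$. If $F\leq2X$, then $m\leq3X$. By \eqref{childcost}, \eqref{Aprime} and Lemma \ref{weight},
\[
\cost(u',Q')\leq9MA\,m\lambda(m)\leq27MA\,X\lambda(X).
\]

Suppose that $F>2X$. Then $x$ is in an inner block, $R'>0$ on $Q'$, and $m\geq F/2>X$. Hence
\[
\cost(u',Q')\leq F\sup_{Q'}\psi(A',u')+9MA\,X\lambda(X).
\]
By \eqref{Wb} and \eqref{uprime}, $|u'-v(z)|\leq CAp^{-4}$ on $Q'$. So the supremum is at most $\psi(A',v(z))+CMAp^{-4}$. By \eqref{Fb} we have $m\geq HS/(4p)$, and so $A\leq A'\leq(1+a)A$ by \eqref{Aprime}. Lemma \ref{weight} now gives $\psi(A',v(z))\leq\Psi$.
\end{proof}

The next lemma contains the gain. For type I it comes from the artificial sources. For types II and III it comes from \eqref{lift}.

\begin{lemma}\label{block}
For every inner block $B$ we have $\int_BF\Psi\,dx\leq(1-c/p)\,\cost\,|B|$.
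\end{lemma}
\begin{proof}
For a function $g$ on $B$ we write, using \eqref{mu},
\[
[g]=\frac1{\mu|B|}\int_Bhw^{-2}Sg\,dx=\frac1N\sum_j\int_{|y|_\infty\leq r/(2w)}S(\theta_j,y)\,g\,dy .
\]
Here $j$ runs over the $N$ boxes of $B$. The functions $S$ and $SZ$ are trigonometric polynomials in $\theta$ of degree at most two. Their averages over the $\theta_j$ therefore equal their averages over the circle. Since $r/w$ is large by \eqref{rbound}, we get
\[
[1]\leq1,\qquad[Z]\geq\gamma/2 .
\]
The inequality $e^x-1\leq xe^x$ and the boundedness of $S$ give $a\leq CLS^{-1/4}$. Since $\rho^{1/2}$ is integrable,
\[
[a]\leq CL,\qquad[a^2]\leq CL^2 .
\]

Let $\psi_0=\psi(A,v_0)$. Then $A\leq\psi_0\leq9MA$, and $\mu\psi_0\leq\cost$ by the definition of the cost. So it suffices to prove that
\[
I:=\frac1{\mu|B|}\int_BF\Psi\,dx\leq(1-c/p)\psi_0 .
\]

For types II and III we have $I=[\Psi]$. By Taylor's formula and Lemma \ref{weight},
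\[
[\psi(A,v)]\leq\psi_0-\frac\gamma8Mh+CM\frac{h^2}A\leq\psi_0-cMh .
\]
For type II this gives
\[
I\leq\psi_0-cMA\frac{\log^2p}p+CMAL .
\]
For type III it gives
\[
I\leq\psi_0-\frac{cMA}p+CA(L+ML^2).
\]
Since $M=\sqrt p$ and $p$ is large, in both cases $I\leq\psi_0-cMA/p$ with a smaller $c$. This is enough, because $\psi_0\leq9MA$.

Consider type I. The function $Z$ is Lipschitz and has maximum $1$. So the set where $Z\geq1-(\log p)^{-2}$ contains the product of an arc in $\theta$ and a ball in $y$, both of radius $c(\log p)^{-2}$. At least $cN(\log p)^{-2}$ of the phases $\theta_j$ lie in the arc. By Lemma \ref{artificial}(3),
\[
\frac1{\mu|B|}\int_BF\,dx\leq1-c(\log p)^{-2d-4}.
\]
Also $\Psi\leq\psi_0+CMh_0+2MAa$. Together with \eqref{Fb} and $A\leq\psi_0$, this gives
\[
I\leq\psi_0\Big(1-c(\log p)^{-2d-4}+Cp^{-1/2}\log^2p\Big)\leq(1-c/p)\psi_0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
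It remains to prove \eqref{gain}. We first integrate the error terms of Lemma \ref{pointwise} over $P_t$.

By \eqref{Fb} and \eqref{means}, $\int F\leq Cb$. On active patches $hw^{-2}\geq H/p$, so
\[
\lambda(p^{-5}Y_1)\leq\big(p^{22}\yy^{d+2}\big)^s\leq2\yy .
\]
By \eqref{means}, the term $Cp^{-5}Y_1$ of $X$ contributes at most $Cp^{-5}b$ to $\int X\lambda(X)$. For the term $X_0$ we use H\"older's inequality, $|P_t|\leq1$ and Lemma \ref{newsource}:
\[
\int_{P_t}X_0\lambda(X_0)\,dx\leq C\frac bN\Big(\frac{p^{16}HN}b\Big)^s\leq CbN^{31s-1}\leq Cbp^{-3}.
\]
Here we used $p^{16}\leq N^4$, $H\leq N^{25}$, $1/b\leq N$ and $31s\leq1/4$.

The inner blocks are disjoint subsets of $P_t$, and $Ab\leq\cost$ by \eqref{costb}. Lemmas \ref{pointwise} and \ref{block} therefore give
\[
\sum_{Q'}\cost(u',Q')\,|Q'_t|\leq\cost\,\big((1-c/p)|P_t|+Cp^{-5/2}\big).
\]
This holds for all $t\in\R$. We apply it at the times $t$ and $t\pm1/K$, and use \eqref{phi2} and the Lipschitz continuity of $|P_t|$. We obtain
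\begin{align*}
\sum_{Q'}\cost(u',Q')\,\varphi_{Q'}(t)&\leq(1+3p^{-2})\,\cost\,\big((1-c/p)|P_t|+Cp^{-5/2}\big)\\
&\leq(1-p^{-2})\,\cost\,\big(|P_t|+p^{-2}\big).
\end{align*}
This is \eqref{gain} for $t\in[0,2]$. For other $t$, both sides of \eqref{gain} vanish.
\end{proof}

\section{Proof of the main results}\label{proofs}
We now fix $p\geq p_0(d)$, where $p_0(d)$ is so large that the preceding estimates hold.

\begin{proof}[Proof of Theorem \ref{main2}]
In this proof $C_*$ denotes constants which may depend on $d$, $p$ and $v$, but not on $\ell$ or $k$.

\textbf{Step 1: the initial cost.} Tile $\R^{1+d}$ by cells of size $\ell$, and let $\mathcal Q_0$ be the finite family of those which meet the support of $R(v)$. For small $\ell$ their union is a compact subset of $\Omega$. Moreover, $v$ is admissible on each of them, with $b\leq C_*\ell^{\alpha+2}$. By \eqref{Abound} and \eqref{costb},
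\[
\cost(v,Q)\leq C_*\ell^{-2\alpha-2}b^{1-s}\leq C_*\ell^{-\alpha-s(\alpha+2)}\leq C_*\ell^{-1}.
\]
Also $\sum_{Q\in\mathcal Q_0}\varphi_Q(t)\leq C_*$ for all $t$.

\textbf{Step 2: the iteration.} Let $u_0=v$. Suppose that $u_k$ is admissible on each cell of a finite family $\mathcal Q_k$ of cells with disjoint interiors. We apply Proposition \ref{step} to each of these cells. Let $W_k\in C_0^\infty(\Omega)$ be the sum of the resulting functions, let $\mathcal Q_{k+1}$ be the family of all the new cells, and put $u_{k+1}=u_k+W_k$. By \eqref{gain},
\[
\sum_{Q\in\mathcal Q_k}\cost(u_k,Q)\,\varphi_Q(t)\leq C_*\ell^{-1}(1-p^{-2})^k,\qquad t\in\R .
\]
The terms of $W_k$ have disjoint supports, so \eqref{energy} gives
\begin{equation}\label{sum1}
\sup_t\Big(\|\nabla W_k(t)\|_{L^2}^2+\|W_k(t)\|_{L^{p+1}}^{p+1}\Big)\leq C_*\ell^{-1}(1-p^{-2})^k .
\end{equation}
Each term is supported in a cell of size at most $\ell$. By the Poincar\'e inequality,
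\begin{equation}\label{sum2}
\sup_t\|W_k(t)\|_{L^2}^2\leq C_*\ell\,(1-p^{-2})^k .
\end{equation}
The source $R(u_k)$ vanishes outside the cells. By \eqref{costR} and \eqref{phi},
\begin{equation}\label{sum3}
\sup_t\|R(u_k)(t)\|_{L^1}\leq C_*\ell^{-1}(1-p^{-2})^k .
\end{equation}

\textbf{Step 3: the limit.} By \eqref{sum1} and \eqref{sum2}, the series $\sum_k(W_k,\partial_tW_k)$ converges in $\mathcal E$, uniformly in $t$. Thus $W=\sum_kW_k$ belongs to $\mathcal X$. It is supported in the union of the cells of $\mathcal Q_0$, and $\sup_t\|W(t)\|_{L^2}\leq C_*\ell^{1/2}$, which is less than $\epsilon$ for small $\ell$.

We have $u_k\to v+W$ in $L^{p+1}_{\rm loc}(\Omega)$. Hence $f(u_k)\to f(v+W)$ in $L^1_{\rm loc}(\Omega)$. By \eqref{sum3}, $\square(v+W)+f(v+W)=0$ in $\mathcal D'(\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Apply Theorem \ref{main2} to a non-zero $v\in C_0^\infty(\Omega)$, with $\epsilon<\sup_t\|v(t)\|_{L^2}$. Then $u=v+W$ is non-zero and has compact support in $\Omega$. Extended by zero, it is a weak solution on $\R^{1+d}$.
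\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Fix data in $C_0^\infty\times C_0^\infty$. Since $p$ is large, $f$ has enough derivatives for the standard local theory in $H^k$ with $k>d/2+3$. It gives a $C^3$ solution $v$ on some interval $[0,T]$, which conserves energy and is supported in some ball $|x|\leq\varrho$. We continue $v$ to $[T,\infty)$ by a weak solution satisfying the energy inequality. Then $v$ is a weak solution on $[0,\infty)$ and satisfies \eqref{ei}.

Let $g$ be a solution given by Theorem \ref{main1}. Its energy is a continuous, compactly supported function of $t$. After a translation we may assume that it is largest at $t=0$. The functions $g_\ell(z)=\ell^{-\alpha}g(z/\ell)$ are also solutions, with
\[
\mathrm E(g_\ell;t)=\ell^{d-2-2\alpha}\,\mathrm E(g;t/\ell),\qquad\|g_\ell(0)\|_{L^2}^2=\ell^{d-2\alpha}\|g(0)\|_{L^2}^2 .
\]
Take $\ell$ so small that $g_\ell$ is supported in $\{|t|<T/4,\ |x|<1\}$. For $x',x''\in\R^d$ with $|x'|,|x''|>\varrho+1$, let
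\[
u(t,x)=v(t,x)+g_\ell(t,x-x')+g_\ell(t-T/2,x-x''),\qquad t\geq0 .
\]
The three terms have disjoint supports, so $u$ is a weak solution. The last two are never non-zero at the same time. Therefore
\[
\mathrm E(u;t)\leq\mathrm E(v;0)+\mathrm E(g_\ell;0)=\mathrm E(u;0).
\]
Different points $x''$ give different solutions with the same initial data. These data converge in $\mathcal E$ to the data of $v$ as $\ell\to0$. Since $C_0^\infty\times C_0^\infty$ is dense in $\mathcal E$, this proves (2). Omitting the second term of $u$ proves (1).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BSSY} J. Bourgain, P. Shao, C. D. Sogge, X. Yao, \emph{On $L^p$-resolvent estimates and the density of eigenvalues for compact Riemannian manifolds}, Comm. Math. Phys. 333 (2015).
\bibitem{BV} T. Buckmaster, V. Vicol, \emph{Nonuniqueness of weak solutions to the Navier--Stokes equation}, Ann. of Math. 189 (2019).
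\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009).
\bibitem{DW} A. J. Devaney, E. Wolf, \emph{Radiating and nonradiating classical current distributions and the fields they generate}, Phys. Rev. D 8 (1973).
\bibitem{GV} J. Ginibre, G. Velo, \emph{The global Cauchy problem for the non linear Klein--Gordon equation}, Math. Z. 189 (1985).
\bibitem{IMM} S. Ibrahim, M. Majdoub, N. Masmoudi, \emph{Well- and ill-posedness issues for energy supercritical waves}, Anal. PDE 4 (2011).
\bibitem{KLU} Y. Kurylev, M. Lassas, G. Uhlmann, \emph{Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations}, Invent. Math. 212 (2018).
\bibitem{LUW} M. Lassas, G. Uhlmann, Y. Wang, \emph{Inverse problems for semilinear wave equations on Lorentzian manifolds}, Comm. Math. Phys. 360 (2018).
\bibitem{Le} G. Lebeau, \emph{Perte de r\'egularit\'e pour les \'equations d'ondes sur-critiques}, Bull. Soc. Math. France 133 (2005).
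\bibitem{LN} R. Lidl, H. Niederreiter, \emph{Finite Fields}, 2nd ed., Cambridge University Press, 1997.
\bibitem{Li} J.-L. Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, Paris, 1969.
\bibitem{MP} N. Masmoudi, F. Planchon, \emph{On uniqueness for the critical wave equation}, Comm. Partial Differential Equations 31 (2006).
\bibitem{Sc} V. Scheffer, \emph{An inviscid flow with compact support in space-time}, J. Geom. Anal. 3 (1993).
\bibitem{Se} I. E. Segal, \emph{The global Cauchy problem for a relativistic scalar field with power interaction}, Bull. Soc. Math. France 91 (1963).
\bibitem{SWZ} F. Shao, D. Wei, Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear wave equation}, Forum Math. Pi 13 (2025).
\bibitem{ST} J. Shatah, A. S. Tahvildar-Zadeh, \emph{On the Cauchy problem for equivariant wave maps}, Comm. Pure Appl. Math. 47 (1994).
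\bibitem{Sh} A. Shnirelman, \emph{On the nonuniqueness of weak solution of the Euler equation}, Comm. Pure Appl. Math. 50 (1997).
\bibitem{St} W. A. Strauss, \emph{On weak solutions of semi-linear hyperbolic equations}, An. Acad. Brasil. Ci\^enc. 42 (1970).
\bibitem{Str} M. Struwe, \emph{On uniqueness and stability for supercritical nonlinear wave and Schr\"odinger equations}, Int. Math. Res. Not. (2006), Art. ID 76737.
\bibitem{Tao} T. Tao, \emph{Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE 9 (2016).
\bibitem{Wi} K. Widmayer, \emph{Non-uniqueness of weak solutions to the wave map problem}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015).
\end{thebibliography}

\end{document}
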